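\documentclass{amsart}

\usepackage{amssymb,mathtools,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\SH}{\mathcal{H}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Rational genus and tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etnyre and Honda found a closed 3-manifold with no tight contact structure for either orientation, and it is a long-standing question how common such manifolds are. We answer the Dehn filling form of this question. An irreducible 3-manifold with torus boundary has at most one filling that is irreducible or a rational homology sphere and carries no tight contact structure, and this bound is sharp. The proof uses the extremal relative $\rm Spin^c$ structures of a knot. We also show that a random 3-manifold carries a tight contact structure and, using the middle relative $\rm Spin^c$ structures of Wu and Yang, that the branched double cover of a quasi-alternating link carries one for each orientation.
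\end{abstract}

\maketitle

\section{Introduction}

This paper uses the rational genus of knots to produce tight contact structures, first on a single rational homology sphere and then on the Dehn fillings of a manifold with torus boundary.

Call a closed orientable 3-manifold \textit{tight} if it carries a tight contact structure for at least one of its two orientations. Etnyre and Honda \cite{EH} showed that $P\#-P$ is not tight, where $P$ is the Poincar\'e sphere. An irreducible manifold is tight if it has positive first Betti number \cite{Gabai,ET,Bowden,KR}, if it is toroidal \cite{ColinTor,HKMconvex}, or if it is Seifert fibered \cite{LS}. This leaves the hyperbolic rational homology spheres, and the natural way to study these in families is Dehn filling.

Tight structures on various ranges of fillings have been obtained from Reeb dynamics \cite{CH}, from rational open books \cite{HP,Conway}, and from contact surgery \cite{MT}. The closest earlier result is due to Li, Wan and Zhou \cite{LWZ}, who proved that every negative surgery on a knot in $S^3$ carries a tight contact structure. For a general one-cusped hyperbolic manifold, as far as we know, it was open even whether all but finitely many fillings are tight. We prove the best possible statement.

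\begin{theorem}\label{main}
Let $M$ be a compact, connected, orientable, irreducible 3-manifold whose boundary is a torus. Among the slopes $\alpha$ for which $M(\alpha)$ is irreducible or a rational homology sphere, there is at most one for which $M(\alpha)$ is not tight.
\end{theorem}

\begin{remark}
The exception does occur, even for hyperbolic $M$: take the exterior of a hyperbolic knot in $P\#-P$, which exists by \cite{Myers}. We do not decide whether the exceptional filling can be irreducible. That is equivalent to the existence problem for all closed hyperbolic 3-manifolds.
\end{remark}

The main case is $b_1(M)=1$. Then the slopes other than the rational longitude $\lambda_r$ are parametrized by an angle $t(\alpha)\in(0,\pi)$, defined in Section \ref{notation}, and we can say which orientation works. Let $c^+$ denote the Ozsv\'ath--Szab\'o contact class in $HF^+$. A contact structure with $c^+\neq0$ is tight \cite{OSc}.

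\begin{theorem}\label{threshold}
Let $M$ be as in Theorem \ref{main}, oriented, with $b_1(M)=1$. There is $t_0\in[0,\pi]$ such that $M(\alpha)$ carries a contact structure with $c^+\neq0$ whenever $t(\alpha)<t_0$, and $-M(\alpha)$ carries one whenever $t(\alpha)>t_0$.
\end{theorem}

\bigskip
These results come from a statement about one knot. Let $K$ be a knot of order $p$ in a rational homology sphere $Y$. Its \textit{rational genus} $\|K\|$ is the minimum of $-\chi(S)/2p$ over the connected surfaces $S$ in the exterior whose boundary is a coherently oriented family of curves winding $p$ times along $K$; see \cite{CG}. Ni and Wu \cite{NW} proved
\begin{equation}\label{NWbound}
2\|K\|+1\geq\max_{\s\in{\rm Spin^c}(Y)}\{d(Y,\s)-d(Y,\s+PD[K])\},
\end{equation}
with equality if $K$ is \textit{Floer simple}, that is, if $\dim\HFK(Y,K)=|H_1(Y)|$. Wu and Yang \cite{WY} explained this bound by singling out the \textit{middle} relative $\rm Spin^c$ structures, at which the two filtrations of the knot Floer complex are in balance. The two sides of (\ref{NWbound}) are twice the largest Alexander grading of $\HFK$ and twice the largest grading of a middle structure.

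We apply this comparison to contact classes in Theorem \ref{knot}(2). The extremal part of $\HFK$ carries one contact class for each orientation of $Y$, and each class is tested by one of the two filtrations. If the extremal structure is a middle one and its group has rank one, both classes survive. If $\|K\|<\frac12$, at least one class survives.

\begin{theorem}\label{knot}
Let $K$ be a knot with irreducible exterior in a rational homology sphere $Y$.
\begin{enumerate}
\item If $\|K\|<\frac12$, then $Y$ or $-Y$ carries a contact structure with $c^+\neq0$.
\item If $K$ is Floer simple, or if its exterior is fibered and equality holds in (\ref{NWbound}), then both $Y$ and $-Y$ carry one.
\end{enumerate}
\end{theorem}

For fibered Floer simple knots, tightness follows from \cite{HP} and was observed by Ni and Vafaee \cite{NV}. We give two applications.

\begin{theorem}\label{QA}
The branched double cover of a quasi-alternating link carries a tight contact structure for each orientation.
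\end{theorem}

\begin{theorem}\label{random}
Let $w_n$ be a random walk on the mapping class group of a closed surface of genus at least two, whose step distribution has finite support generating the group as a semigroup. The probability that the Heegaard splitting with gluing map $w_n$ defines a tight manifold tends to $1$ as $n\to\infty$.
\end{theorem}

This is the model of random 3-manifolds introduced by Dunfield and Thurston \cite{DT}.

\bigskip
The proof of Theorem \ref{threshold} has three steps.
\begin{enumerate}
\item A sutured hierarchy gives a contact structure with nonzero invariant on each orientation of the knot exterior. This is due to Honda, Kazez and Mati\'c \cite{HKMtaut,HKMsut}; see \cite{EV,LWZ} for related uses for knots. We prove that the two invariants pair to $1$. This is a sutured analogue of the Kronheimer--Mrowka pairing for taut foliations \cite[Section 41]{KM}, and it is what frees us from assuming that $M$ is fibered.
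\item We extend both structures over a filling whose core has rational genus less than $\frac12$, and show that they cannot both lose their invariant. Baldwin and Vela-Vick \cite{BVV} earlier played the two orientations against each other for fibered knots, for a different purpose.
\item We carry the surviving invariant to all slopes on one side by a symplectic cobordism. Slopes of small rational genus are dense, so at most one slope is missed.
\end{enumerate}

\subsection{Organization.} Section \ref{algebra} contains the two facts about knot Floer complexes that we need. Section \ref{pairing} proves the pairing formula. In Section \ref{fillings} we extend contact structures over Dehn fillings and compute their invariants. Section \ref{proofs} proves the theorems above.

\subsection{Notation.}\label{notation} Floer homology has coefficients in $\F=\mathbb{Z}/2$. Contact structures on oriented manifolds are positive and cooriented. We write them as $\zeta$ or $\eta$, and keep $\xi$ for relative $\rm Spin^c$ structures.

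Until Section \ref{mainproofs}, $M$ is oriented and irreducible, $T=\partial M$ is a torus, $b_1(M)=1$, and $M$ is not a solid torus. We fix a connected norm-minimizing surface $S$ that generates $H_2(M,\partial M)$ and whose boundary consists of coherently oriented curves of slope $\lambda_r$. For a slope $\mu\neq\lambda_r$, the core $K$ of $Y=M(\mu)$ has order $p=|\mu\cdot\partial S|$, and $\|K\|=-\chi(S)/2p$. We write $\Gamma_\mu$ for two sutures of slope $\mu$.

Regard $H^1(T;\R)$ as the space of constant 1-forms on $T$. Choose a basis $q_0,q_1$ such that $q_0(\lambda_r)=0$ and
\[q(t)=(\cos t)\,q_0+(\sin t)\,q_1\]
is a positive contact form on $T\times\R$, where $t$ increases in the outward direction. For $\alpha\neq\lambda_r$, let $t(\alpha)\in(0,\pi)$ be the angle at which $q(t)$ vanishes on $\alpha$. We write $\alpha\leq\mu$ if $t(\alpha)\leq t(\mu)$. Reversing the orientation of $M$ reverses this order.

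\section{Extremal and middle relative $\rm Spin^c$ structures}\label{algebra}

\subsection{Knot Floer complexes.}
We follow the conventions of \cite[Section 2]{WY}. A relative $\rm Spin^c$ structure $\xi$ for $(Y,K)$ has an underlying $\rm Spin^c$ structure $\s$ and an Alexander grading $A(\xi)\in\mathbb{Q}$, with $A(\xi+PD[\mu])=A(\xi)+1$. The complex $C_\xi=CFK^\infty(Y,K,\xi)$ has two filtrations $i$ and $j$. We use a reduced model, so that
\[C_\xi\{i=a,\,j=b\}\cong\HFK(Y,K,\xi+(b-a)PD[\mu]).\]
The subcomplex $C_\xi\{i\leq0\}$ computes $HF^-(Y,\s)$, and the quotient complex $C_\xi\{j\geq0\}$ computes $HF^+(Y,\s+PD[K])$. By \cite{Ni} and \cite[Theorem 2.2]{NW}, the largest and smallest Alexander gradings of $\HFK(Y,K)$ are $\pm A_{\max}$, where
\begin{equation}\label{genus}
A_{\max}=\|K\|+\frac12=\frac{p-\chi(S)}{2p}.
\end{equation}

The inclusions of $C_\xi\{\max(i,j)\leq0\}$ into $C_\xi\{i\leq0\}$ and into $C_\xi\{j\leq0\}$ act on homology modulo $U$-torsion as $U^{V_\xi}$ and $U^{H_\xi}$.

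\begin{theorem}{\rm\cite[Propositions 2.3 and 2.6]{WY}}\label{middle}
Each $\s\in{\rm Spin^c}(Y)$ underlies exactly one relative $\rm Spin^c$ structure $\xi^0_\s$ at which $V=H$, called the middle one. Its Alexander grading is
\[A(\xi^0_\s)=\tfrac12 d(Y,\s)-\tfrac12 d(Y,\s+PD[K]).\]
\end{theorem}

\subsection{Two maps at an extremal structure.}
Call $\xi$ \textit{extremal} if $A(\xi)=A_{\max}$. Then $C_\xi$ is supported in $\{j\leq i\}$. So $C_\xi\{i=j=0\}$ is a quotient of $C_\xi\{i\leq0\}$ and a subcomplex of $C_\xi\{j\geq0\}$, and we obtain maps
\[HF^-(Y,\s)\xrightarrow{\ \pi_\xi\ }\HFK(Y,K,\xi)\xrightarrow{\ \iota_\xi\ }HF^+(Y,\s+PD[K]).\]
They commute with the isomorphisms induced by Heegaard moves, since those come from filtered homotopy equivalences.

\begin{remark}\label{transpose}
Reversing the orientation of $Y$ replaces $C_\xi$ by its dual and negates the Alexander grading. The dual of $\HFK(Y,K,\xi)$ becomes extremal again after the two basepoints are exchanged. Its map $\iota$ is then the transpose of $\pi_\xi$, under the duality between $HF^+(-Y)$ and $HF^-(Y)$.
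\end{remark}

\begin{lemma}\label{both}
If an extremal $\xi$ is a middle structure, then $\iota_\xi\circ\pi_\xi\neq0$.
\end{lemma}

\begin{proof}
We have $C_\xi\{\max(i,j)\leq0\}=C_\xi\{i\leq0\}$, so $V_\xi=0$, and hence $H_\xi=0$. Thus $H_*(C_\xi\{i\leq0\})$ and $H_*(C_\xi\{j\leq0\})$ have the same image in $H_*(C_\xi)\cong\F[U,U^{-1}]$, say $\F[U]\cdot a$. The image of $H_*(C_\xi\{j\leq-1\})$ is $\F[U]\cdot Ua$, so $a$ is nonzero in $H_*(C_\xi\{j\geq0\})$. Therefore the composite $C_\xi\{i\leq0\}\to C_\xi\to C_\xi\{j\geq0\}$ is nonzero on homology. It induces $\iota_\xi\circ\pi_\xi$.
\end{proof}

\begin{lemma}\label{either}
If $\|K\|<\frac12$ and $\xi$ is extremal, then $\ker\iota_\xi\subset{\rm im}\,\pi_\xi$.
\end{lemma}

\begin{proof}
By (\ref{genus}), any two Alexander gradings of $\HFK(Y,K)$ differ by less than $2$. So $C_\xi$ is supported in $\{i-1\leq j\leq i\}$, and
\[C_\xi\{j\leq-1\}\subset C_\xi\{i\leq0\}.\]
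Let $x\in C_\xi\{i=j=0\}$ satisfy $\iota_\xi(x)=0$. Then $\partial y=x+u$ for some $y\in C_\xi$ and some $u\in C_\xi\{j\leq-1\}$. Hence $x+u$ is a cycle in $C_\xi\{i\leq0\}$, and $\pi_\xi[x+u]=x$.
\end{proof}

\section{Sutured hierarchies and the pairing of contact classes}\label{pairing}

\subsection{Gluing maps.}
For a balanced sutured manifold $X=(X,\gamma)$, put $\SH(X)=SFH(-X,-\gamma)$. A contact structure $\zeta$ on $X$ with convex boundary divided by $\gamma$ has an invariant $EH(\zeta)\in\SH(X)$, which lies in a single relative $\rm Spin^c$ structure and vanishes if $\zeta$ is overtwisted \cite{HKMsut}. If $X$ is a product, then $\SH(X)=\F$ is generated by the invariant of its tight structure.

Let $\overline X=(-X,\gamma)$ be the mirror of $X$. Exchanging the $\alpha$- and $\beta$-curves of a diagram gives a perfect pairing
\[\langle\ ,\ \rangle:\SH(X)\otimes\SH(\overline X)\to\F,\]
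which does not depend on the diagram \cite{JZ}.

A decomposing surface $F\subset X$ is \textit{good} if it has no closed component and every component of $\partial F$ crosses the sutures. Such an $F$ can be regarded as a convex surface whose dividing set is \textit{$\partial$-parallel}: it consists of arcs that cut off disjoint half-disks. Cutting along this convex surface gives the sutured decomposition $X\rightsquigarrow X'$ along $F$ \cite{HKMtaut}. Regluing defines a map
\[\Phi_F:\SH(X')\to\SH(X).\]
We use the following properties.
\begin{itemize}
\item[(G1)] Gluing maps take the invariant of a contact structure to the invariant of the glued structure. They respect composition, and attaching an $I$-invariant collar induces the identity \cite{HKMtqft}.
\item[(G2)] Gluing along a surface with $\partial$-parallel dividing set preserves the nonvanishing of $EH$ \cite[Theorem 6.2]{HKMsut}.
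\item[(G3)] Gluing maps are composites of contact handle maps, which are computed from an arbitrary admissible diagram as follows \cite{JZ}. A contact 1-handle adds a band to the Heegaard surface and acts as the identity on generators. A contact 2-handle adds a band, an $\alpha$-curve and a $\beta$-curve. The new curves cross at one point $c$ inside the band, and the map is $\mathbf y\mapsto\mathbf y\times c$.
\end{itemize}
For $\Phi_F$ only 1-handles and 2-handles are needed, and they are attached near the two copies of $F$ in $\partial X'$. Indeed, one can drill out Legendrian arcs of $F$ that miss its dividing set and cut it into disks with one dividing arc each. The disks give the 1-handles and the arcs give the 2-handles.

\subsection{The pairing formula.}
The surface $F$ also decomposes $\overline X$ into $\overline{X'}$. Write $\overline\Phi_F:\SH(\overline{X'})\to\SH(\overline X)$ for the corresponding gluing map.

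\begin{proposition}\label{isometry}
If $X\rightsquigarrow X'$ is a decomposition of balanced sutured manifolds along a good surface $F$, then
\[\langle\Phi_F(a),\overline\Phi_F(b)\rangle=\langle a,b\rangle\]
for all $a\in\SH(X')$ and $b\in\SH(\overline{X'})$.
\end{proposition}

\begin{proof}
Let $Q\subset\partial X'$ be a regular neighborhood of the two copies of $F$. The sutures of $X'$ meet $Q$ in a $\partial$-parallel set of arcs, and they meet every component of $\partial Q$. If $Z$ is a balanced sutured manifold whose boundary contains a copy of $Q$, identifying the two copies of $F$ gives a sutured manifold $Z^F$. For instance, $(X')^F=X$. In the cases we use, $Z^F$ is balanced. Define
\[\Psi_Z=\overline\Phi_F^{\,*}\circ\Phi_F:\SH(Z)\to\SH(Z^F)\to\SH(Z),\]
where the star denotes the transpose. We must show that $\Psi_{X'}=\id$. We compute $\Psi$ in a model of rank one and then glue the model to $X'$.

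\medskip
\noindent\textbf{Step 1}: \textit{The model.} Let $N=Q\times[0,1]$ be the $I$-invariant neighborhood of the convex surface $Q$, with rounded edges, and identify $Q$ with $Q\times\{1\}$. Rounding joins the dividing arcs near each component of $\partial Q$ into one curve parallel to that component. So $N$ is a product sutured manifold, consisting of two copies of $F\times I$.

The manifold $N^F$ is $F\times I$. The arcs of its sutures that cross a given component of $\partial F$ are joined alternately above and below $F$, and they form one zigzag curve parallel to that component. So $N^F$ is a product too. The groups of $N$, of $N^F$ and of their mirrors are therefore all $\F$. Both $\Phi_F$ and $\overline\Phi_F$ are nonzero by (G2), and hence $\Psi_N=\id$.

\medskip
\noindent\textbf{Step 2}: \textit{Attaching the model.} Glue $Q\times\{0\}\subset\partial N$ to $Q\subset\partial X'$. The result is a copy of $X'$ in which $Q\times\{1\}$ plays the role of $Q$. This gives a gluing map
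\[G:\SH(X')\otimes\SH(N)\to\SH(X').\]
With the invariant contact structure on $N$, the operation only adds an $I$-invariant collar to $X'$. So by (G1), $G(a\otimes1)=a$. The same gluing, applied to $X'\sqcup N^F$, gives a map $G':\SH(X')\otimes\SH(N^F)\to\SH(X)$.

\medskip
\noindent\textbf{Step 3}: \textit{Commutation.} We claim that
\begin{equation}\label{commute}
\Phi_F\circ G=G'\circ(\id\otimes\Phi_F),\qquad
\overline\Phi_F^{\,*}\circ G'=G\circ(\id\otimes\overline\Phi_F^{\,*}).
\end{equation}
The maps $G$ and $G'$ come from the same contact 1-handles and 2-handles, attached near the two surfaces glued in Step 2. The handles of $\Phi_F$ and $\overline\Phi_F$ are attached in the interior of $Q\times\{1\}$, away from these.

It suffices to treat one handle of each family. By (G3), both can be added to the same diagram, using disjoint bands. Each handle of $G$ or of $\Phi_F$ acts as the identity or as $\mathbf y\mapsto\mathbf y\times c$. The transpose of a handle of $\overline\Phi_F$ either acts as the identity, or sends $\mathbf y\times c'$ to $\mathbf y$ and kills the generators that do not contain $c'$. For different bands these operations commute. This proves (\ref{commute}).

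\medskip
Combining the three steps,
\[\Psi_{X'}(a)=\Psi_{X'}(G(a\otimes1))=G(a\otimes\Psi_N(1))=a.\qedhere\]
\end{proof}

\begin{corollary}\label{pair}
For each slope $\mu\neq\lambda_r$, there are tight contact structures $\zeta$ on $(M,\Gamma_\mu)$ and $\overline\zeta$ on its mirror such that
\[\langle EH(\zeta),EH(\overline\zeta)\rangle=1.\]
In each of them, $S$ is convex with $\partial$-parallel dividing set, and $\partial S$ consists of Legendrian ruling curves.
\end{corollary}

\begin{proof}
Arrange that $\partial S$ meets $\Gamma_\mu$ minimally. Then $S$ is good. Decomposing along it gives the usual sutured complement of $S$, with one suture for each component of $\partial S$. This is taut, because $M$ is irreducible and $S$ is norm-minimizing. By \cite{Gabai} and \cite[Theorem 8.2 and Lemma 4.5]{Juhasz}, it is reduced to a product by a sequence of decompositions along good surfaces.

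Give the product and its mirror their tight structures. Their invariants pair to $1$. Now reglue along all the surfaces, ending with $S$, and apply (G1) and Proposition \ref{isometry} at each step. The resulting structures are tight since their invariants are nonzero.
\end{proof}

\section{Contact structures on Dehn fillings}\label{fillings}

In this section we fix $\mu\neq\lambda_r$ and the structure $\zeta$ of Corollary \ref{pair}. All statements apply equally to $\overline\zeta$ on $-M$.

\subsection{A rotative collar.}

\begin{lemma}\label{collar}
Some collar of $\partial M$ in $(M,\zeta)$ is contactomorphic, by a map preserving slopes, to the part of $(T\times\R,\ker q)$ between arbitrarily small convex perturbations of $T\times\{0\}$ and $T\times\{t(\mu)\}$. Moreover, orient $S$ so that the linear curves parallel to $\partial S$ on the intermediate tori $T\times\{t\}$ are positively transverse to $\zeta$. Then
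\[\rot(\partial S)=\chi(S)-p.\]
\end{lemma}

\begin{proof}
We construct boundary-parallel convex tori $T_0=\partial M,T_1,T_2,\dots$, each with two dividing curves. Let $s_k$ be the dividing slope of $T_k$ and put $n_k=|s_k\cdot\partial S|$, so that $n_0=p$. Let $S_k$ be a copy of $S$ in the part of $M$ bounded by $T_k$, with boundary consisting of ruling curves, or of Legendrian divides if $s_k=\lambda_r$. Then $\tb(\partial S_k)=-n_k$. Put $\rho_k=\rot(\partial S_k)$. Since $\zeta$ is tight, Eliashberg's inequality \cite{El92} gives
\begin{equation}\label{Benn}
\rho_k\geq\chi(S)-n_k.
\end{equation}

Suppose that $n_k>0$, and make $S_k$ convex, with negative region $R_-$. It has $n_k$ dividing arcs, and $\rho_k=\chi(S)+n_k-2\chi(R_-)$. By tightness, each disk component of $R_-$ has a dividing arc in its boundary. So equality in (\ref{Benn}) forces every dividing arc to cut off a half-disk of $R_-$. Conversely, since the dividing set of $S=S_0$ is $\partial$-parallel, equality holds for $k=0$ with one of the two orientations of $S$. Fix that orientation.

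Assume that equality holds for $k$ and that $n_k>0$. A half-disk provides a bypass for $T_k$ along a ruling curve of slope $\lambda_r$ \cite[Section 3.4]{Honda}. The bypass is degenerate if $|s_k\cdot\lambda_r|=1$. It still exists in that case because $S$ is not a disk: if the dividing set is a single arc, first fold along a nonseparating curve. Attaching the bypass gives $T_{k+1}$. By \cite[Lemma 3.15]{Honda}, $s_{k+1}$ is the next vertex of the shortest path in the Farey graph that descends from $\mu$ to $\lambda_r$. In particular $n_{k+1}<n_k$.

The layer between $T_{k+1}$ and $T_k$ is a basic slice. Evaluating its relative Euler class on the annuli between $\partial S_{k+1}$ and $\partial S_k$ gives
\[\rho_{k+1}-\rho_k=\pm(n_k-n_{k+1}),\]
according to the sign of the slice. The minus sign would contradict (\ref{Benn}). Hence equality holds for $k+1$, and all the slices have the same sign.

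The process stops at slope $\lambda_r$. The union of the slices is a minimally twisting layer all of whose basic slices have one sign. By \cite[Theorem 2.2 and Proposition 5.1]{Honda}, it is the universally tight layer described in the statement.

It remains to identify the orientation we fixed. Let $\epsilon=1$ if the linear curves parallel to $\partial S$ are positively transverse, and $\epsilon=-1$ otherwise. In the model, $\epsilon\,\partial S_k$ is a Legendrian approximation of the positively transverse linear curves. So
\[\tb(\partial S_k)-\epsilon\rho_k=(\epsilon-1)n_k-\epsilon\chi(S)\]
is their self-linking number, and does not depend on $k$. Since $n_1\neq n_0$, we get $\epsilon=1$.
\end{proof}

For a slope $\alpha\leq\mu$, truncate the model at $T\times\{t(\alpha)\}$ and collapse the characteristic leaves of this torus, which have slope $\alpha$. This contact cut \cite{Lerman} produces a contact structure $\zeta(\alpha)$ on $M(\alpha)$ to which the core is transverse. Here we take the perturbation of $T\times\{0\}$ small enough to miss the finitely many tori under discussion.

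\subsection{The contact class of the filling.}
We need the relation between sutured and closed contact invariants. Recall that $\SH(M,\Gamma_\mu)=\HFK(-Y,K)$ for $Y=M(\mu)$.

\begin{theorem}{\rm\cite{LOSS,SV,OSt}}\label{LOSS}
Let $K$ be a transverse knot in a contact rational homology sphere $(Y,\eta)$, and let $L$ be a Legendrian approximation of $K$. Let $\eta_K$ be the contact structure on $(M,\Gamma_\mu)$ obtained from the exterior of $L$ by attaching the basic slice with outer slope $\mu$ whose sign is that of a negative stabilization. There is a generator $\mathbf x$ of a complex $C_\xi=CFK^\infty(-Y,K,\xi)$ with the following properties.
\begin{enumerate}
\item It is a cycle in $C_\xi\{i\leq0,\,j=0\}$, and it represents $c^+(\eta)$ in $H_*(C_\xi\{j\geq0\})$.
\item It represents $EH(\eta_K)$ in $\HFK(-Y,K,\xi)$.
\item $2pA(\xi)=-\rot(\partial S)$, where $\partial S$ consists of ruling curves of $\eta_K$ that wind positively along $K$.
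\end{enumerate}
\end{theorem}

\begin{remark}
These results are stated in the references for null-homologous knots. Part (1) is the construction of \cite{LOSS} and part (2) is the identification made in \cite{SV}. Both take place in the diagram of an open book with $L$ on a page, and neither uses a Seifert surface. For (3), the class $EH(\eta_K)$ lies in the relative $\rm Spin^c$ structure of the plane field $\eta_K$. So $2pA(\xi)$ is the relative Euler number $\rot(\partial S)$, up to a sign that depends only on conventions. The sign is fixed by the null-homologous case. There the ruling curve has $\tb=-1$, and \cite{OSt} gives $2A(\xi)=sl(K)+1=-\rot(\partial S)$.
\end{remark}

\begin{proposition}\label{class}
The class $EH(\zeta)$ lies in $\HFK(-Y,K,\xi)$ for an extremal $\xi$, and
\[c^+(\zeta(\mu))=\iota_\xi(EH(\zeta)).\]
\end{proposition}

\begin{proof}
Choose a slope $s<\mu$ with $|s\cdot\mu|=1$. A convex perturbation of $T\times\{t(s)\}$ bounds a standard neighborhood of a Legendrian approximation $L$ of the core of $(Y,\zeta(\mu))$. Moving $s$ towards $\mu$ stabilizes $L$ negatively. So the part of the model between the slopes $s$ and $\mu$ is the basic slice in Theorem \ref{LOSS}, and $\zeta(\mu)_K=\zeta$.

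By part (3) and Lemma \ref{collar}, $2pA(\xi)=p-\chi(S)$. Thus $\xi$ is extremal by (\ref{genus}). The projection $C_\xi\{i\leq0,\,j=0\}\to C_\xi\{i=j=0\}$ is then a quasi-isomorphism, and parts (1) and (2) give the formula.
\end{proof}

\subsection{Changing the slope.}
The passage from $\zeta(\mu)$ to $\zeta(\alpha)$ is an admissible transverse surgery. The cobordism used below goes back to Gay \cite{Gay}; see also \cite{BE}. We include a toric construction of it.

\begin{proposition}\label{monotone}
If $c^+(\zeta(\mu))\neq0$, then $c^+(\zeta(\alpha))\neq0$ for every slope $\alpha\leq\mu$.
\end{proposition}

\begin{proof}
There is a decreasing sequence of slopes from $\mu$ to $\alpha$ in which consecutive terms have distance one. So it suffices to show that $c^+(\zeta(\beta))\neq0$ implies $c^+(\zeta(\alpha))\neq0$ when $\alpha<\beta\leq\mu$ and $|\alpha\cdot\beta|=1$. Orient $\alpha$ and $\beta$ so that $q(t)$ is positive on both for small $t>0$. Replacing $q$ by $-q$ beforehand if necessary, we may assume that it gives the coorientation of $\zeta$.

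Fix $t_1\in(0,t(\alpha))$ and a contact form for $\zeta(\beta)$ that equals $q$ for $t\geq t_1$. Let $r>0$ be the radial coordinate of its symplectization. Over the solid torus $\{t\geq t_1\}$, the symplectization is toric, with moment image the sector
\[\{r\,q(t)\mid r>0,\ t_1\leq t\leq t(\beta)\}\subset H^1(T;\R).\]
The circles of slope $\beta$ are collapsed over the edge $t=t(\beta)$. Perform the symplectic cut that removes $\{u\mid u(\alpha)<-1\}$ and collapses the circles of slope $\alpha$ over the new edge $u(\alpha)=-1$. This edge starts on the edge $t=t(\beta)$ and runs parallel to the ray $t=t(\alpha)$. The new corner is smooth because $\alpha,\beta$ is a basis of $H_1(T)$.

Let $(W,\omega)$ be the part $\delta\leq r\leq R$ of the result, with $\delta$ small and $R$ large. Its boundary component $r=\delta$ is unaffected by the cut, so it is the concave boundary $(M(\beta),\zeta(\beta))$. The component $r=R$ is $M(\alpha)$. Choose $v\in H^1(T;\R)$ with $v(\alpha)=1$, and a function $h(t)$ equal to $0$ near $t_1$ and to $1$ for $t\geq(t_1+t(\alpha))/2$. On $r=R$, replace the 1-form $Rq(t)$ by
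\[\theta=Rq(t)+h(t)\,v.\]
This vanishes on $\alpha$ over the new edge, so it extends smoothly over the core. As $R\to\infty$, the path $\theta/R$ converges to $q$ in $C^1$. Hence, for large $R$, $\theta$ is a contact form and $\omega$ is positive on its kernel. Its direction rotates monotonically from $q(t_1)$ to $q(t(\alpha))$, so it defines $\zeta(\alpha)$.

Thus $(M(\alpha),\zeta(\alpha))$ is a weakly convex boundary of $W$. It is a rational homology sphere, so $\omega$ is exact near it, and we can add a collar to make it strongly convex \cite[Proposition 4.1]{El04}. By Echeverria \cite{Ech}, a strong symplectic cobordism induces a map on monopole Floer homology that takes the contact class of the convex end to that of the concave end. This class corresponds to $c^+$ under the isomorphisms of \cite{Taubes,CGH}. The proposition follows.
\end{proof}

\section{The proof of the main theorems}\label{proofs}

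\subsection{Labels of slopes.}
For each $\mu\neq\lambda_r$, fix $\zeta$ and $\overline\zeta$ as in Corollary \ref{pair}, and write $x=EH(\zeta)$ and $\overline x=EH(\overline\zeta)$. By Proposition \ref{class}, $x$ lies in an extremal summand $\HFK(-Y,K,\xi)$. The class $\overline x$ lies in a single summand and pairs nontrivially with $x$, so it is a functional on $\HFK(-Y,K,\xi)$. Proposition \ref{class}, applied to both orientations, and Remark \ref{transpose} give
\begin{equation}\label{three}
\overline x(x)=1,\qquad c^+(\zeta(\mu))=\iota_\xi(x),\qquad c^+(\overline\zeta(\mu))=\overline x\circ\pi_\xi.
\end{equation}
We record the outcome with Rasmussen's symbols, which are used in \cite{WY} for the two maps of a mapping cone.

\begin{definition}
The slope $\mu$ has label
\begin{itemize}
\item[(1)] $\circ$ if $\iota_\xi(x)\neq0$ and $\overline x\circ\pi_\xi\neq0$;
\item[(2)] $+$ if $\iota_\xi(x)\neq0$ and $\overline x\circ\pi_\xi=0$;
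\item[(3)] $-$ if $\iota_\xi(x)=0$ and $\overline x\circ\pi_\xi\neq0$;
\item[(4)] $\ast$ if $\iota_\xi(x)=0$ and $\overline x\circ\pi_\xi=0$.
\end{itemize}
\end{definition}

\begin{proposition}\label{labels}
Let $K$ be the core of $Y=M(\mu)$.
\begin{enumerate}
\item If $\|K\|<\frac12$, then the label of $\mu$ is not $\ast$.
\item If $K$ is Floer simple, or if $M$ is fibered and equality holds in (\ref{NWbound}), then the label of $\mu$ is $\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $\iota_\xi(x)=0$. By Lemma \ref{either}, $x=\pi_\xi(a)$ for some $a$. Then $(\overline x\circ\pi_\xi)(a)=\overline x(x)=1$.

(2) We claim that $\xi$ is a middle structure and that $\HFK(-Y,K,\xi)=\F$. If $K$ is Floer simple, then $C_\xi$ has a single generator, which lies on $i=j$, and the claim is clear.

In the second case, the extremal summands have total dimension one, because the sutured complement of $S$ is a product \cite{Juhasz}. Both sides of (\ref{NWbound}) are unchanged when the orientation of $Y$ or of $K$ is reversed, by the conjugation symmetry of $d$. So Theorem \ref{middle} and (\ref{genus}) show that some middle structure for $(-Y,K)$ is extremal. Its summand is nonzero by Lemma \ref{both}, so it is $\xi$. This proves the claim.

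By Lemma \ref{both}, $\pi_\xi$ is now surjective and $\iota_\xi$ is injective. Since $x$ and $\overline x$ are nonzero, the label is $\circ$.
\end{proof}

\subsection{The proof of Theorems \ref{main}, \ref{threshold} and \ref{knot}}\label{mainproofs}
The rational homology sphere fillings of a solid torus are $S^3$ and the lens spaces. These are Stein fillable with both orientations, and so have contact structures with $c^+\neq0$. We may therefore assume in all three proofs that $M$ is not a solid torus.

\begin{proof}[Proof of Theorem \ref{knot}]
Combine Proposition \ref{labels} with (\ref{three}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
By (\ref{three}) and Proposition \ref{monotone}, the following hold.
\begin{itemize}
\item[(a)] If $\mu$ has label $+$ or $\circ$, then $M(\alpha)$ has a contact structure with $c^+\neq0$ for all $\alpha\leq\mu$.
\item[(b)] If $\mu$ has label $-$ or $\circ$, then $-M(\alpha)$ has one for all $\alpha\geq\mu$.
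\end{itemize}
Let $t_0$ be the supremum of $t(\mu)$ over the slopes with label $+$ or $\circ$, and let $t_0=0$ if there are none. The assertion for $t(\alpha)<t_0$ follows from (a).

Suppose that $t(\alpha)>t_0$. Every open interval of slopes contains slopes at arbitrarily large distance from $\lambda_r$. So we can choose $\mu$ with
\[t_0<t(\mu)<t(\alpha)\qquad\text{and}\qquad|\mu\cdot\partial S|>-\chi(S).\]
The core of $M(\mu)$ has rational genus less than $\frac12$, so the label of $\mu$ is not $\ast$. It is not $+$ or $\circ$, by the definition of $t_0$. Hence it is $-$, and (b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An irreducible filling with $b_1>0$ has a taut foliation \cite{Gabai} and is therefore tight \cite{ET,Bowden,KR}. If some filling is a rational homology sphere, then $b_1(M)=1$, and such fillings are those with $\alpha\neq\lambda_r$. By Theorem \ref{threshold}, they are tight unless $t(\alpha)=t_0$.
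\end{proof}

\subsection{$L$-space fillings and the proof of Theorem \ref{QA}}
Rasmussen and Rasmussen \cite{RR} showed that if $M$ has two $L$-space fillings, then its $L$-space slopes form an interval, and the core of $M(\mu)$ is Floer simple for every $\mu$ in the interior of that interval. Proposition \ref{labels}(2), together with (a) and (b), shows that such an $M$ has no exceptional slope.

\begin{corollary}\label{Lspace}
Let $M$ be as in Theorem \ref{main}, and suppose that it has two $L$-space fillings. Then every rational homology sphere filling of $M$ is tight. The fillings in the interior of the $L$-space interval carry tight contact structures for both orientations.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{QA}]
A connected sum of oriented manifolds carries a tight contact structure if and only if each summand does \cite{ColinSum}. We induct on the determinant of the link $J$, starting from the unknot.

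Let $J_0$ and $J_1$ be the resolutions of $J$ at a quasi-alternating crossing. They are quasi-alternating and have smaller determinant. By \cite{OSb}, there is a manifold $M'$ with torus boundary such that
\[\Sigma(J_0)=M'(\alpha),\qquad\Sigma(J_1)=M'(\beta),\qquad\Sigma(J)=M'(\alpha+\beta),\]
where $|\alpha\cdot\beta|=1$. These are $L$-spaces, and $|H_1(\Sigma(J))|=|H_1(\Sigma(J_0))|+|H_1(\Sigma(J_1))|$. Repeated use of the surgery exact triangle shows that all slopes $a\alpha+b\beta$ with $a,b\geq0$ are $L$-space slopes.

Write $M'=M\#Z$ with $M$ irreducible and $Z$ closed. Then $\alpha+\beta$ is interior to the $L$-space interval of $M$. So $M(\alpha+\beta)$ carries a tight structure for each orientation, by Corollary \ref{Lspace}. The same is true of $Z$ by induction, since it is a summand of $\Sigma(J_0)$. Hence it is true of $\Sigma(J)=M(\alpha+\beta)\#Z$.
\end{proof}

\subsection{The proof of Theorem \ref{random}}
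Call a mapping class \textit{bad} if its Heegaard splitting has Hempel distance at least $3$ and defines a manifold that is not tight. Such a splitting is strongly irreducible, and the manifold is irreducible. By Maher \cite{Maher}, the splitting of $w_n$ has distance at least $3$ with probability tending to $1$. So it suffices to show that $w_n$ is bad with probability tending to $0$.

Let $\tau_1$ and $\tau_2$ be the Dehn twists along curves $c_1$ and $c_2$ that meet once.

\begin{lemma}\label{grid}
For any mapping classes $f,f'$ and integers $m,k\geq1$, there are at most $4k$ pairs $(a,b)\in\{1,\dots,k\}^2$ for which $f\tau_1^{ma}\tau_2^{mb}f'$ is bad.
\end{lemma}

\begin{proof}
It suffices to show that each bad pair lies in a row or a column containing at most two bad pairs. Fix a bad pair $(a,b)$. Parametrize its Heegaard surface so that the two handlebodies are attached by means of $f\tau_1^{ma}$ and $\tau_2^{mb}f'$. Changing $a$ is then a Dehn surgery on $c_1$, and changing $b$ is a Dehn surgery on $c_2$. The slopes are $\mu+jm\sigma$ with $j\in\mathbb{Z}$, where $\mu$ is the meridian and $\sigma$ is the surface framing.

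Suppose that three values of $a$ give bad pairs. By Theorem \ref{main}, the exterior of $c_1$ is reducible, so it is $M\#Z$ with $Z$ closed and $Z\neq S^3$. The three fillings are irreducible, so the corresponding fillings of $M$ are all $S^3$. By \cite{GL}, $M$ is a solid torus. Its meridian has distance one from $\mu+jm\sigma$ for three values of $j$, and therefore equals $\sigma$. Thus $c_1$ bounds a disk that induces the surface framing. By Scharlemann's no nesting lemma for strongly irreducible splittings \cite[Lemma 2.2]{Sch}, $c_1$ then bounds a disk in one of the two handlebodies.

If three values of $b$ also give bad pairs, the same holds for $c_2$. Since $c_1$ and $c_2$ meet once, the two disks lie in different handlebodies, and the splitting is stabilized. This contradicts the bound on its distance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Let $\nu$ be the step distribution, and suppose that the identity is a product of $m\geq1$ elements of its support. Then $1$, $\tau_1^m$ and $\tau_2^m$ all lie in the support of $\nu^{*\ell}$ for some multiple $\ell$ of $m$. Fix $k$, and let $u$ be the distribution of $\tau_1^{ma}\tau_2^{mb}$ for $(a,b)$ uniform in $\{1,\dots,k\}^2$. Then
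\[\nu^{*2k\ell}=\epsilon u+(1-\epsilon)\nu'\]
for some $\epsilon>0$ and some probability measure $\nu'$.

Generate the walk in independent blocks of $2k\ell$ steps, drawing each block from $u$ with probability $\epsilon$ and from $\nu'$ otherwise. With probability tending to $1$, some block is drawn from $u$. Condition on the position of the first such block and on everything outside it. By Lemma \ref{grid}, $w_n$ is then bad with probability at most $4/k$. Since $k$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
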